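\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nb}{\overline{\nabla}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newenvironment{pf}{\noindent\textbf{Proof:}}{\hfill$\Box$\medbreak}
\numberwithin{equation}{section}

\title{Small lattices in $PU(n,1)$ are arithmetic in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for large $n$ the smallest covolume of a lattice in $PU(n,1)$ is $V_n=\exp((\frac12+o(1))n^2\log n)$, and that a non-arithmetic lattice has covolume at least $V_n^{2-o(1)}$. In particular, the smallest complex hyperbolic orbifolds and manifolds of large dimension are arithmetic.
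\end{abstract}

\maketitle

\section{Introduction}

After the work of Margulis, Corlette and Gromov--Schoen, real and complex hyperbolic spaces are the only irreducible symmetric spaces of non-compact type that can have non-arithmetic quotients of finite volume. In the real case such quotients exist in all dimensions, by the construction of Gromov and Piatetski-Shapiro.

For $PU(n,1)$ with $n\geq2$, the known examples have $n=2$ or $3$, see \cite{DM,DPP,Der,Yu}. There are also few known constraints on the examples that may exist in higher dimension. Their traces are algebraic integers \cite{EG,BFMS,BU}, and they have finitely many maximal totally geodesic subspaces \cite{BFMS,BU}. These results leave open the possibility that, for large $n$, non-arithmetic lattices are far smaller than arithmetic ones.

This is the obstacle to Siegel's problem, which asks for the lattices of smallest covolume. Emery and Stover \cite{ES} solved it among non-cocompact arithmetic lattices, and found that the minimum grows super-exponentially with $n$. For arbitrary lattices there is an explicit lower bound due to Adeboye and Wei \cite{AW}, but it tends to zero.

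The purpose of this paper is to remove the arithmeticity assumption in all large dimensions.

\begin{thm}\label{thm:siegel}
For $n$ large enough, every lattice of smallest covolume in $PU(n,1)$ is arithmetic. The same holds for the smallest cocompact lattices, the smallest torsion-free lattices and the smallest non-cocompact lattices. The latter are therefore the lattices over $\Q(\sqrt{-3})$ found in \cite{ES}.
\end{thm}

This follows from a lower bound of the shape that Prasad's formula gives for arithmetic lattices.

\begin{thm}\label{thm:volume}
There is a constant $C$ with the following property. Let $A>0$, and let $n$ be large in terms of $A$. If $\Gamma\subset PU(n,1)$ is any lattice, with adjoint trace field of degree $d$, then
$$\log\vol(\Gamma\backslash\B^n)\geq \min(d,n^A)\left(\tfrac12n^2\log n-Cn^2\right).$$
\end{thm}

A non-arithmetic lattice has $d\geq2$. We do not decide whether such lattices exist for $n\geq4$, and we have not computed how large $n$ must be.

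The Vinberg/Mostow criterion says that a lattice is arithmetic when its non-trivial Galois conjugates are unitary. Our main tool says that in high dimension they are always nearly so. Let $\D_{p,q}$ be the symmetric space of $PU(p,q)$. If $f:\B^n\to\D_{p,q}$ is holomorphic, and equivariant for a homomorphism $\Gamma\to PU(p,q)$, we write $\tau(f)$ for the mean of $|df(v)|^2$ over the unit tangent bundle of $\Gamma\backslash\B^n$. This is a normalized Toledo invariant, and the Milnor--Wood inequality reads $\tau(f)\leq\min(p,q)$.

\begin{thm}\label{thm:gap}
Let $\nu>0$, and let $n$ be large in terms of $\nu$. Let $\Gamma\subset PU(n,1)$ be a lattice, let $p+q=n+1$, and let $f:\B^n\to\D_{p,q}$ be an equivariant holomorphic map. Then either $f$ is an isometry onto a ball, or $\tau(f)\leq n^{-\nu}$.
\end{thm}

The proof of Theorem~\ref{thm:volume} goes as follows.
\begin{enumerate}
\item Each Galois conjugate gives an equivariant holomorphic map (section~\ref{sec:galois}).
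\item Its derivative has small operator norm (section~\ref{sec:eigen}).
\item This improves to Theorem~\ref{thm:gap} (section~\ref{sec:gap}).
\item For moderate $d$ we conclude with a spectral gap, and for very large $d$ with a height gap (section~\ref{sec:volume}).
\end{enumerate}

Steps (2) and (3) take the most work. Both use means of quartic expressions in the Taylor coefficients of $f$, which can be read as sums of squares in two ways. In high dimension the two readings have opposite signs, and their difference contains the curvature of the target. The use of two such readings comes from the conformal bootstrap, which was applied to hyperbolic surfaces in \cite{KMP}. We also borrow an entropy argument from the theory of random walks \cite{EK}, and the proof of Proposition~\ref{prop:height} is a quantitative version of an idea in Breuillard's height gap theorem \cite{Br}.

\section{Basic facts about equivariant holomorphic maps}\label{sec:basics}

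We realize $\D_{p,q}$ as the set of $q\times p$ matrices with $\|u\|_\infty<1$, where $1\leq p\leq q$ and $p+q=n+1$. Here $\|\cdot\|_\infty$ is the operator norm. The Hilbert--Schmidt norm is $\|\cdot\|$, and it gives the metric at the origin. Thus $\B^n=\D_{1,n}$ has curvature between $-4$ and $-1$.

The constants in $O(\cdot)$ and $\lesssim$ never depend on $n$, $p$, $\Gamma$ or $f$. They may depend on auxiliary data fixed independently of $n$, such as exponents, polynomials and the sizes of sets of indices. A quantity is \emph{negligible} if it is $O(n^{-\nu})$ for every $\nu$. A property holds \emph{almost always} if it fails on a set of negligible measure.

Let $X=\Gamma\backslash\B^n$ and $\Omega=\Gamma\backslash PU(n,1)$, and let $\E$ be the mean over $\Omega$. A point of $\Omega$ is a point $x\in X$ with a unitary frame $e_1,\dots,e_n$. Moving $x$ and $f(x)$ to the origins turns $f$ into a map $u:\B^n\to\D_{p,q}$ with $u(0)=0$, defined up to $U(p)\times U(q)$.

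For a non-empty set $I$ of indices, put $u_I=\partial_Iu(0)$, and put $\theta_a=\partial_au(0)$. We also allow vectors and repeated indices as subscripts. Unions of sets are written by juxtaposition, and $\av$ denotes an average over indices. By the Schwarz lemma, $\|u(z)\|_\infty\leq|z|$. Hence $\|\theta_v\|_\infty\leq|v|$ and $\|u_I\|_\infty\lesssim1$. We set
$$\sigma=\av_a\theta_a^*\theta_a,\qquad\sigma'=\av_a\theta_a\theta_a^*,\qquad g=\tr\sigma=\tr\sigma'.$$
These do not depend on the frame, and $\tau(f)=\E g$. For unit vectors $e,e'$ we have $\sum_a|\langle\theta_ae,e'\rangle|^2\leq1$, so that
\begin{equation}\label{eq:rank}
0\leq\sigma\leq q/n,\qquad 0\leq\sigma'\leq p/n .
\end{equation}

Let $\nabla_a$ and $\nb_a$ be the $(1,0)$ and $(0,1)$ covariant derivatives in the direction $e_a$. The transvection sending $w$ to $0$ is $u\mapsto u-w+uw^*u$, to first order in $w$. Using this in the source and in the target gives
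\begin{equation}\label{eq:ward0}
\nabla_au=\partial_au-\theta_a,\qquad\nb_au=-z_a\sum_bz_b\partial_bu+u\theta_a^*u .
\end{equation}
In particular, for a set $I$,
\begin{equation}\label{eq:ward}
\nabla_au_I=u_{Ia},\qquad
\nabla_a(u_I^*)=-(|I|-1)1_{a\in I}\,u_{I\setminus a}^*+\sum_{I=J\sqcup J'}u_J^*\theta_au_{J'}^*,
\end{equation}
the sum being over ordered pairs of non-empty sets. We use three rules repeatedly.

\smallskip\noindent\textbf{(A)} \emph{If $\Phi$ is a bounded Lipschitz function on $\Omega$, then $\E\nabla_a\Phi=0$.} This is the invariance of Haar measure.

\smallskip\noindent\textbf{(B)} \emph{Let the matrix $Z$ be linear or antilinear in $e_c$, with $\|Z\|_\infty\lesssim1$, and let $K,K'$ not involve $e_c$. Fix $x$ and the other frame vectors that occur. Then the mean of $\|KZK'\|^2$ over $e_c$ is $\lesssim\|K\|^2\|K'\|^2/n$.} Indeed, $e_c$ is uniform on a sphere of dimension $2n-O(1)$, so each entry of $Z$ has mean square $O(1/n)$ in any orthonormal bases.

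\smallskip\noindent\textbf{(C)} \emph{Let $Y_C,Y'_D$ be expressions in which each index of $C$, resp.\ $D$, occurs once in a factor $u$ and once in a conjugate factor. Choose $C$ and $D$ independently, with given sizes, among at least $n/4$ otherwise unused indices. Then}
$$\av_{C,D}\E\langle Y_C,Y_D'\rangle=E_0+\sum_{i\geq1}O(n^{-i})E_i .$$
Here $E_0$ is the value for disjoint $C$ and $D$. The term $E_i$ is obtained from it by \emph{crossing} $i$ disjoint pairs $(c,c')\in C\times D$, that is, by exchanging $c$ and $c'$ in the conjugate factors. Indeed, by the first fundamental theorem for $U(n)$, a mean with repeated indices is the sum of the means obtained by splitting them into distinct pairs in all possible ways. The coefficient of $E_i$ is thus the average of $\binom{|C\cap D|}{i}$.

\section{Arithmeticity and Galois conjugates}\label{sec:galois}

The following is \cite[Theorem 1.5]{BFMS} together with \cite[Theorem 1.3.1]{BU}. It rests on work of Simpson and of Esnault--Groechenig \cite{EG}.

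\begin{thm}\label{thm:hodge}
Let $\Gamma\subset PU(n,1)$ be a lattice, $n\geq2$. Its adjoint trace field $k$ is totally real. There is an adjoint $k$-group $\mathbf G$ of type ${}^2A_n$, which becomes inner over a CM field $E$, such that $\Gamma\subset\mathbf G(k)$. The group $\Gamma$ is Zariski dense in ${\rm Res}_{k/\Q}\mathbf G$ and preserves an $\mathcal O_k$-lattice in the Lie algebra. On a finite cover of $X$, the Galois conjugates of the standard representation underlie polarized complex variations of Hodge structure. The sum of their adjoints, over the embeddings of $k$, underlies an integral variation.
\end{thm}

In particular $\Gamma$ is arithmetic if $d=[k:\Q]=1$. For an embedding $\iota:k\to\R$, the identity component of $\mathbf G^\iota(\R)$ is some $PU(p,q)$. Let $\D_\iota$ be its symmetric space, which may be a point.

\begin{prop}\label{prop:maps}
For each $\iota$ there is a $\Gamma$-equivariant holomorphic map $f_\iota:\B^n\to\D_\iota$. It is not an isometry unless $\iota$ is the identity.
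\end{prop}

\begin{pf}
We first work on a smooth finite cover of $X$. As in \cite{BKU}, we play Griffiths transversality against the Ax--Schanuel theorem. Suppose the conjugate variation, of rank $n+1$, has at least three non-zero Hodge pieces. Let $F$ be the top piece, of rank $a$, and let $b$ be the rank of the next one. Then $a+b\leq n$.

On the universal cover, the natural map $\mathbb P(F)\to\mathbb P^n$ has rank at most $a+b-1$, by transversality. Its fibers thus have dimension at least $n-b\geq1$. So through every point there is an analytic set $\{x:v\in F_x\}$ of positive dimension and of codimension at most $b$. In the compact dual of the period domain, the condition $v\in F$ is algebraic of codimension $n+1-a>b$. The theorem of Bakker and Tsimerman \cite{BT} says that such an intersection of excess dimension projects into a proper weakly special subvariety of $X$. The monodromy of that subvariety is not Zariski dense in ${\rm Res}_{k/\Q}\mathbf G$.

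On the other hand, a subvariety through a very general point is a general member of a dominant family. Its monodromy is therefore normal in a finite index subgroup of $\Gamma$, see \cite[Chapter 2]{Ko}. If the subvariety has positive dimension, this monodromy is infinite, since an algebraic curve has no non-constant map to $\B^n$. It is then Zariski dense, because ${\rm Res}_{k/\Q}\mathbf G$ is $\Q$-simple. This is a contradiction.

So there are at most two Hodge pieces, and the period map takes values in $\D_\iota$. A variation on an irreducible local system is unique up to a shift. Taking the cover to be Galois, we see that the period map is equivariant under all of $\Gamma$. If it is an isometry, then $\iota$ fixes all adjoint traces.
\end{pf}

\section{The eigenvalues of $\sigma$ and $\sigma'$}\label{sec:eigen}

In this section and the next, $f$ is as in Theorem~\ref{thm:gap} and is not an isometry onto a ball. We fix $\kappa=1/300$ and $\eps=n^{-\kappa/10}$. Our aim is to show that $\sigma,\sigma'\leq\eps$ almost always.

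\subsection{A bound for the trace}

Put $\{a,b,c\}=\theta_a\theta_b^*\theta_c+\theta_c\theta_b^*\theta_a$, and define $h\geq0$ on $X$ by
$$h^2=\av_c\left(\|\nabla_c\sigma\|^2+\|\nabla_c\sigma'\|^2\right)+\tfrac12\av_{a,b,c}\|\{a,b,c\}\|^2 .$$
Let $\Phi_b=\sum_{a,c}\tr(\theta_b^*\theta_cu_{ac}^*\theta_a)=n\sum_c\tr(\theta_b^*\theta_c\nb_c\sigma)$. By \eqref{eq:ward0}, $\nb_bu_{ac}=\{a,b,c\}-\delta_{ab}\theta_c-\delta_{bc}\theta_a$. Differentiating the three factors $\theta_c$, $u_{ac}^*$ and $\theta_a$ therefore gives
\begin{equation}\label{eq:div}
\sum_b\nabla_b\Phi_b=n^3h^2-n^2(\tr\sigma^2+\tr\sigma'^2).
\end{equation}

\begin{prop}\label{prop:trace}
Almost always, $g\leq n^{1-2\kappa}$ and $h\leq n^{-\kappa}$.
\end{prop}

\begin{pf}
For a function $\phi$ on $X$, Cauchy--Schwarz gives $|\sum_b\Phi_b\nabla_b\phi|\leq n^2h\sqrt g\,|\nabla\phi|$. We have $|\nabla h|\lesssim\sqrt n$, and $\tr\sigma^2,\tr\sigma'^2\leq g\leq n$. Multiply \eqref{eq:div} by $h^{2m}$ and use (A). We get
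\begin{equation}\label{eq:moments}
\E h^{2m+2}\lesssim\E\big(\sqrt{g/n}\;h^{2m}\big)\qquad(m\geq0).
\end{equation}
All moments of $h$ are thus bounded, so $h\leq n^{1/6}$ almost always. We show that $g/n\lesssim n^{-1/66}$ at every such point. A second use of \eqref{eq:moments} then finishes the proof.

Write $|Z|=\|Z\|/\sqrt n$, and extend $p\times p$ matrices by zero to size $n$. For independent uniform unit vectors $v,w$, put
$$Y=\theta_v^*\theta_v,\qquad Z=\theta_v^*\theta_w,\qquad U=(Z+Z^*+i)(Z+Z^*-i)^{-1}.$$
Primes will denote independent copies. The products $\{v,w,v'\}$ and $\{v,w,v\}$ are $O(n^{-1/3})$ in mean square for $|\cdot|$. Modulo such terms, $ZY\equiv0$ and
$$YZ'=\theta_v^*\theta_v\theta_{v'}^*\theta_{w'}\equiv-\theta_v^*\theta_{w'}\theta_{v'}^*\theta_v\equiv\theta_{v'}^*\theta_{w'}\theta_v^*\theta_v=Z'Y .$$
Commutators with $U$ and with $Z+Z^*$ have comparable norms. So if $\Psi$ is the mean of the maps $K\mapsto\frac12(K+U'KU'^*)$, the mean of $|\Psi Y-Y|$ is $O(n^{-1/3})$.

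Let $\omega_0$ be the projection onto the line of $\sum_ie_i\otimes e_i$ in $\C^n\otimes\C^n$, and let $\omega_j=(\Psi^j\otimes1)\omega_0$. The von Neumann entropy of $\omega_j$ lies in $[0,2\log n]$. So for some $j\leq n^{1/5}$ it increases by $O(n^{-1/5}\log n)$ from $j$ to $j+1$. This increase is the mean of half the sum of the relative entropies of $\omega_j$ and $U\omega_jU^*$ with respect to $\omega_{j+1}$. By Pinsker's inequality, the trace norm of $\omega_j-U\omega_jU^*$ has mean $O(n^{-1/11})$. Now
$$\tr\big((\omega_j-U\omega_jU^*)(Y\otimes Y^t)\big)=\tfrac1n\tr\big((Y-U^*YU)\Psi^jY\big)=\tfrac12|[U,Y]|^2+O(j|\Psi Y-Y|).$$
Hence $|[Z+Z^*,Y]|^2$ has mean $O(n^{-1/11})$. Averaging over the phase of $w$ gives the same for $|[Z,Y]|^2$, and so for $|YZ|^2$.

By H\"older's inequality, $|Z|^2\leq|YZ|^{2/3}$. Finally the mean of $|Z|^2$ is $\frac1n\tr\sigma'^2\geq(g/n)^2$.
\end{pf}

\subsection{An inequality for a part of the spectrum}

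Let $P=\chi(\sigma)$, where $\chi$ is smooth with values in $[0,1]$. Let $r$ be the rank of $P$, a function on $X$. Put
$$Y(I,J)=Pu_J^*u_IP,\qquad S_j=\av_{|I|=j}u_IP^2u_I^*.$$

\begin{prop}\label{prop:window}
Let $0<\lambda\leq1$, $M>0$ and $n^{-1/2}\leq w\leq1$. Suppose that
\begin{enumerate}
\item[(i)] $\E\|Y(I,J)\|^2\lesssim M/n$ and $\E\|(\sigma-\lambda)Y(I,J)\|^2\lesssim w^2M/n$ for $I\neq J$;
\item[(ii)] $\E\|u_J^*u_IP\|^2\lesssim M$, unless $I=J$ is a singleton;
\item[(iii)] $\E(r\|\nabla_aP\|^2)\lesssim w^2M$, and $\E(r\|Pu_J^*\theta_a\|^2)\lesssim w^2M$ for $J\neq\{a\}$.
\end{enumerate}
Then $\E\tr S_2^2+\E\tr S_1S_2\lesssim wM/(\lambda n)$.
\end{prop}

\begin{pf}
All relations in this proof hold up to $O(wM/n)$. For disjoint sets $A,B,C,D$ of sizes $\alpha,\beta,\gamma,\delta$, put
$$Q(\alpha,\beta,\gamma,\delta)=\E\tr\big(Y(AC,AD)\,Y(BD,BC)\big).$$
Suppose $\gamma,\delta\geq1$, take a new index $a$, and apply (A) to $\tr(Y(AC,ADa)Y(BD,BC))$. We claim that this gives
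\begin{equation}\label{eq:rec1}
Q(\alpha+1,\beta,\gamma,\delta)+Q(\alpha,\beta,\gamma,\delta+1)=(\alpha+\delta-\lambda)Q(\alpha,\beta,\gamma,\delta).
\end{equation}
Indeed, by \eqref{eq:ward}, the terms of $\nabla_aY(I,J)$ that need attention are those containing $\nabla_aP$, and the terms $Pu_{J'}^*\theta_au_{J''}^*u_IP$. The set $I$ contains an index that occurs nowhere else in such a term. Apply (B) to that index. By (iii), the term has mean square $O(w^2M/n)$ unless $J'=\{a\}$, and by (i) it can then be discarded. If $J'=\{a\}$, the index $a$ occurs only in $\theta_a^*\theta_a$, whose mean over $e_a$ is $\sigma+O(1/n)$ in operator norm. By (i) and (ii) we may replace it by $\lambda$. This proves \eqref{eq:rec1}.

Exchanging $\alpha$ with $\beta$, or $\gamma$ with $\delta$, conjugates $Q$. So the three relations symmetric to \eqref{eq:rec1} hold too. The four relations determine $Q$, for $\gamma,\delta\geq1$, from the numbers $Q(0,0,\gamma,1)$. Write $(s)_j=s(s+1)\cdots(s+j-1)$, and define a linear form $\Lambda$ on $s^2\R[s]$ by $\Lambda(s(s)_\gamma)=Q(0,0,\gamma,1)$. We get
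$$Q(\alpha,\beta,\gamma,\delta)=\Lambda\big((-s-\lambda)_\alpha(-s-\lambda)_\beta(s)_\gamma(s)_\delta\big)\qquad(\gamma,\delta\geq1),$$
because the right side satisfies the same relations.

Next apply $\nabla_b$ to $\tr(Y(c,b)Y(a,ac))$. The derivative of the second factor contains $P\theta_c^*\theta_b\theta_a^*\theta_aP$, which we replace by $\lambda Y(b,c)$ as above. The term $P\theta_a^*\theta_b\theta_c^*\theta_aP$ and the terms with $\nabla_bP$ are discarded by (B), applied to $c$. So
$$Q(1,1,1,0)=-Q(0,1,1,1)-\lambda Q(0,0,1,1)=\Lambda(s^3).$$

We now use (C) to compute the mean square norms of
$$\av_aY(ac,a),\qquad\av_aY(Ca,Da)+\lambda Y(C,D),\qquad\av_{|C|=2}u_{Ca}P^2u_C^*,$$
where $(|C|,|D|)=(1,1)$ or $(2,1)$ in the middle expression. The crossed terms contribute $O(M/n^2)$, by (i) and (ii). We find that
$$\Lambda(s^3),\qquad\Lambda(s^4),\qquad\Lambda(s^4(s+1)),\qquad-\Lambda\big((s+\lambda)s^2(s+1)^2\big)$$
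are non-negative. Their sum is $-\lambda Q(0,0,2,2)\leq0$. So these four numbers and $\lambda Q(0,0,2,2)$ are all $O(wM/n)$. Finally $Q(0,0,2,1)=Q(0,0,2,2)-\Lambda(s^3)-\Lambda(s^4)$, and (C) gives $\E\tr S_2S_j=Q(0,0,2,j)$ for $j=1,2$.
\end{pf}

We also need a lower bound for $S_2$. Let $\phi\geq0$ be a bounded Lipschitz function on $X$, and let $a\neq b$. Then
\begin{equation}\label{eq:lower}
\begin{split}
\E(\phi\tr S_2)\geq{}&\E\big(\phi\tr P^2(\sigma-\sigma^2)\big)-\E\big(\phi\|P\theta_a^*\theta_b\|^2\big)\\
&-O(1)\,\E\Big(\|\nabla_b(\phi P^2)\|\big(\|\nabla_b\sigma\|+\sqrt p/n\big)\Big).
\end{split}
\end{equation}
To see this, apply (A) to $\tr(\phi P^2u_{ab}^*\theta_a)$, using $\nabla_bu_{ab}^*=-\theta_a^*+\theta_b^*\theta_b\theta_a^*+\theta_a^*\theta_b\theta_b^*$. Then average over $a\neq b$. We have $\av_{a\neq b}\theta_b^*\theta_b\theta_a^*\theta_a\leq\sigma^2$, because $\av_a(\theta_a^*\theta_a)^2\geq\sigma^2$. For fixed $b$ we have $\sum_{a\neq b}u_{ab}^*\theta_a=n\nb_b\sigma-u_{bb}^*\theta_b$, which gives the last term.

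\subsection{Intermediate eigenvalues}

\begin{prop}\label{prop:middle}
Almost always, $\sigma$ and $\sigma'$ have no eigenvalue in $[\eps,1-\eps]$.
\end{prop}

\begin{pf}
We use only $p,q\leq n$, so by transposition it suffices to treat $\sigma$. Let $w=\eps^5=n^{-\kappa/2}$. Fix $\lambda\in[\eps,1-\eps]$, and let $N_i$ be the number of eigenvalues within $iw$ of $\lambda$. It is enough to exclude $\E N_1^2\geq n^{-\nu}$, for fixed $\nu$ and large $n$.

Assume this inequality. Since $N_i\leq n$, there is an $i$, bounded in terms of $\nu$, with $M:=\E N_{i+1}^2\leq\eps^{-1}\E N_i^2$. Take $\chi=1$ within $iw$ of $\lambda$, and $\chi=0$ beyond $(i+1)w$, with $|\chi'|\leq2/w$. Then $r\leq N_{i+1}$ and $\|\nabla_aP\|\leq2\|\nabla_a\sigma\|/w$.

By (B), the mean of $\|Y(I,J)\|^2$ over frames is $O(r^2/n)$ if $I\neq J$. Similarly, that of $\|Pu_J^*\theta_a\|^2$ is $O(rg/n)$ if $J\neq\{a\}$. With Proposition~\ref{prop:trace}, this gives (i) and (iii) of Proposition~\ref{prop:window}, and (ii) is clear. Hence $\E\tr S_2^2\lesssim\eps^4M/n$.

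Now take $\phi=\tr P^2$ in \eqref{eq:lower}. We have $\E\phi^2\geq\eps M$ and $\|\nabla_b(\phi P^2)\|\lesssim r\|\nabla_bP\|$. Therefore
$$\E(\phi\tr S_2)\geq\tfrac13\eps\,\E\phi^2-O(wM)\geq\tfrac14\eps\,\E\phi^2 .$$
The matrix $S_2$ has size at most $n$, so $\E\tr S_2^2\geq\frac1n\E(\tr S_2)^2\geq\eps^3M/(16n)$. This is a contradiction.
\end{pf}

\subsection{Eigenvalues close to $1$}

By \eqref{eq:rank}, $\sigma'$ has no eigenvalue above $1-\eps$. Let $\cN\subset X$ be the set where $\sigma$ has one.

There is only one such eigenvalue. Otherwise, take two orthonormal eigenvectors $y_1,y_2$, and put $K_iv=\theta_vy_i$. These are contractions $\C^n\to\C^q$ with $\|K_i\|^2\geq(1-\eps)n$, so $\|K_1^*K_2\|^2\geq(1-2\eps)n$. For $|\zeta|=1$, the bound $\|\theta_v\|_\infty\leq|v|$ gives
$$\zeta K_1^*K_2+\bar\zeta K_2^*K_1\leq2-K_1^*K_1-K_2^*K_2 .$$
So the contraction $K_1^*K_2$ has trace norm at most $2\eps n$, which is absurd.

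On $\cN$, write $1-\eta$ for this eigenvalue and $e$ for a unit eigenvector. By \eqref{eq:rank}, $\eta\geq(p-1)/n$. By Proposition~\ref{prop:middle}, the sum $g_0$ of the other eigenvalues almost always satisfies $g_0\leq\eps(p-1)\leq\eps n\eta$.

\begin{prop}\label{prop:eta}
The mean $M=\E(1_\cN\,\eta)$ is negligible.
\end{prop}

\begin{pf}
Suppose $M\geq n^{-\nu}$. Take $\chi=0$ below $1-2\eps$ and $\chi=1$ above $1-\eps$, with $|\chi'|\leq2/\eps$. Almost always, $P$ is the projection onto $\C e$ on $\cN$ and is zero elsewhere. We ignore the exceptional set, and check the hypotheses of Proposition~\ref{prop:window} for $\lambda=1$ and $w=\sqrt\eps$.

The form $m(z)=|z|^2-|\theta_ze|^2$ is positive semidefinite, and $\av_am(e_a)=\eta$. Let $u^{(j)}$ be the part of degree $j$ of $u$. For $|z|\leq1$ and $j\geq2$,
\begin{equation}\label{eq:wiener}
|u^{(j)}(z)e|^2\leq m(z),\qquad|\langle u^{(j)}(z)e,\theta_ze\rangle|\leq m(z).
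\end{equation}
Indeed, for $|z|=1$ the vector function $u(tz)e/t$ is bounded by $1$ on the disk. The first bound is then Parseval's identity. The second is the inequality $|c_j|\leq1-|c_0|^2$ for the coefficients of its component along $\theta_ze$.

Let $I\neq J$. After conjugating we may choose $b\in I\setminus J$. Let $m_0$ be the sum of the $m(e_i)$ over the other indices of $I\cup J$. We claim that $\|Y(I,J)\|\lesssim\sqrt{m_0}$. If $|J|\geq2$, this follows from the first bound in \eqref{eq:wiener}. If $|J|=1$, then $Y(I,J)$ is the coefficient of $z^I\bar z^J$ in $\langle u^{(|I|)}(z)e,\theta_ze\rangle$, or in $-m(z)$ when $|I|=1$. That polynomial is $O(m_0)$ on a polydisk in the variables of $I\cup J$, with radius comparable to $\sqrt{m_0}$ for $z_b$ and to $1$ for the others. The claim follows.

Applying (B) to $b$ now gives (i). For (ii), use \eqref{eq:wiener} if $|I|\geq2$. Otherwise use (i), and note that $\|(1-P)u_J^*u_IP\|^2$ has mean $O((p-1)/n)$ over frames, by (B). In the same way, $\|Pu_J^*\theta_a\|^2$ has mean $O((\eta+g_0)/n)=O(\eps\eta)$ if $J\neq\{a\}$.

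It remains to bound $\nabla_aP$, which vanishes if $p=1$. Let $p\geq2$, so that $\eta\geq1/n$. The gap in the spectrum gives $\|\nabla_aP\|\lesssim\|\nabla_a\sigma\|$. Put $V_c=\sum_a\{a,a,c\}=n(\sigma'\theta_c+\theta_c\sigma)$. Projecting the tensor $\{a,b,c\}$ onto its trace part, we find
$$\tfrac12\sum_{a,b,c}\|\{a,b,c\}\|^2\geq\frac1{n+1}\sum_c\|V_c\|^2\geq2\sum_c\langle V_c,\theta_c\rangle-(n+1)ng .$$
Here $\sum_c\langle V_c,\theta_c\rangle=n^2(\tr\sigma^2+\tr\sigma'^2)$. On $\cN$, identity \eqref{eq:div} therefore gives
$$n^3\av_c\|\nabla_c\sigma\|^2-\sum_b\nabla_b\Phi_b\leq(n+1)ng-n^2\tr\sigma^2\lesssim n^2(\eta+g_0)\lesssim n^3\eps\eta .$$
Multiply by $\tr P$, whose gradient vanishes almost always, and use (A). We get $\E(1_\cN\|\nabla_a\sigma\|^2)\lesssim\eps M$, which completes (iii).

So $\E\tr S_2^2$ and $\E\tr S_1S_2$ are $O(wM/n)$. On $\cN$ we have $0\leq nS_1\leq1$ and $\tr(1-nS_1)\leq n\eta$. Hence
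$$\tr S_2=n\tr S_1S_2+\tr\big((1-nS_1)S_2\big)\leq n\tr S_1S_2+\sqrt{n\eta}\,\|S_2\|,$$
and $\E\tr S_2\lesssim\sqrt w\,M$. But \eqref{eq:lower} with $\phi=1$, and the estimates above, give $\E\tr S_2\geq(1-O(\eps))M$. This is a contradiction.
\end{pf}

\begin{prop}\label{prop:small}
The set $\cN$ has negligible measure. Hence $\sigma,\sigma'\leq\eps$ almost always.
\end{prop}

\begin{pf}
If $p\geq2$, then $\eta\geq1/n$ and Proposition~\ref{prop:eta} applies. Let $p=1$, so that $\theta=du(0)$ is a square matrix, and put $W=-\log|\det\theta|^2$. Since $f$ is not an isometry, $W>0$ by Cartan's theorem. We work where $W\leq1/n$. There \eqref{eq:ward0} gives
$$\sum_a\nb_a\nabla_aW=(n+1)(n-\tr\theta^*\theta)=(1+o(1))\,nW .$$
We claim that $|\nabla_1W|\leq(\frac89+o(1))\sqrt n\,W$ in every frame.

Rotate the target so that $\theta$ is positive Hermitian. Then $T=\tr(1-\theta)=(\frac12+o(1))W$. For unit $z$, the function $1-\langle u(tz),z\rangle/t$ has non-negative real part on the disk. Average it over all unit $z$ with $z_1=\rho\in[0,1]$. Its Taylor coefficients become
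$$\mu_j=\rho^j\big(\alpha_j\rho^2+\beta_j(1-\rho^2)\big),$$
where $\alpha_0+(n-1)\beta_0=T$ and $2\alpha_1+(n-1)\beta_1=-\sum_a\langle u_{1a},e_a\rangle$.

By the Herglotz representation, $|\mu_j|\leq2\mu_0$, so $\alpha_j,\beta_j=O(T)$. The inequality $9\cos\varphi\leq8+\cos3\varphi$ gives moreover $9|\mu_1|\leq16\mu_0+|\mu_3|$. At $\rho^2=1/n$ this reads
$$|\alpha_1+(n-1)\beta_1|\leq\tfrac{16}9\sqrt n\,T+O(T).$$
The claim follows, since $\nabla_1W=-\sum_a\langle\theta^{-1}u_{1a},e_a\rangle=2\alpha_1+(n-1)\beta_1+O(T)$.

Thus $\sum_a\nb_a\nabla_a\log W\geq n/10$ and $|\nabla\log W|\leq\sqrt n$. Integrate by parts against a function of $W$ that is $1$ below $1/(2n)$ and $0$ above $1/n$. We find that the measure of $\{W\leq1/(2n)\}$ is at most a constant times that of $\{1/(2n)\leq W\leq1/n\}$. The latter set lies in $\cN$. Finally, $\eta\geq n^{-3}$ wherever $W\geq1/(2n)$ on $\cN$, and Proposition~\ref{prop:eta} shows that this happens on a negligible set.
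\end{pf}

\section{The proof of Theorem~\ref{thm:gap}}\label{sec:gap}

Put $\eps_1=\eps^{1/3}=n^{-\kappa/30}$. For each fixed $I$ we have, almost always,
\begin{equation}\label{eq:opnorm}
\|u_I\|_\infty\leq\eps_1 .
\end{equation}
Indeed, suppose $\sigma,\sigma'\leq\eps$, and let the $\xi_a$ be independent standard Gaussians. Then $\|\sum\xi_a\theta_a\|_\infty\geq t$ with probability at most $(n+1)e^{-t^2/2n\eps}$, see \cite{Tr}. So every $L^m$ norm of $\|\theta_1\|_\infty$ on $\Omega$ is $O(\eps^{2/5})$. The operator norm defines the Kobayashi metric of $\D_{p,q}$. Integrating along geodesics, we get the same bound for $\|u(z)\|_\infty$ when $|z|\leq\frac12$. Cauchy's formula and Markov's inequality give \eqref{eq:opnorm}.

\subsection{The K\"ahler potential}

Consider
\begin{equation}\label{eq:ell}
\ell(z,w)=-\log\det\big(1-u(w)^*u(z)\big)=\sum_{m\geq1}\frac1m\tr\big(u(w)^*u(z)\big)^m .
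\end{equation}
For non-empty $I,J$, let $\ell_{I,J}$ be the coefficient of $z^I\bar w^J$. It is $O(n)$, and its conjugate is $\ell_{J,I}$. The terms of \eqref{eq:ward0} that involve $\theta_a$ contribute $-\tr(u(w)^*\theta_a)$ to $\nabla_a\ell$, and this does not depend on $z$. So for $a\notin I$,
$$\nabla_a\ell_{I,J}=\ell_{Ia,J}-(|J|-1)1_{a\in J}\,\ell_{I,J\setminus a}.$$

We now put $Q(\alpha,\beta,\gamma,\delta)=\E(\ell_{AC,AD}\,\ell_{BD,BC})$, and define $\Lambda$ from $Q$ as before. Relation \eqref{eq:rec1} holds exactly, with $\lambda=0$, as soon as $\gamma\geq1$ and $\beta+\delta\geq1$. Its right side is zero if $\alpha=\delta=0$. It follows that
\begin{equation}\label{eq:exact}
Q(\alpha,\beta,\gamma,\delta)=\Lambda\big((-s)_\alpha(-s)_\beta(s)_\gamma(s)_\delta\big)
\end{equation}
for $\gamma,\delta\geq1$. By induction on $\alpha$, it also holds for $\delta=0$ and $\alpha,\beta,\gamma\geq1$.

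\subsection{An estimate that improves itself}

Fix two disjoint blocks of $\lfloor n/3\rfloor$ indices. For disjoint sets $I,I'$ outside the blocks, put
$$T^\gamma_{I,I'}=\av_C\,u_{CI}\otimes\overline{u_{CI'}},$$
where $C$ runs over the subsets of size $\gamma$ of one block. We call this tensor \emph{closed}, and write $T^\gamma$, if $I=I'=\emptyset$. Otherwise we call it \emph{open}. For non-empty $J$ outside the blocks, let $V_J$ be the positive operator $x\mapsto u_Ju_J^*x+xu_J^*u_J$, acting on the first tensor factor.

Let $\mathcal S(k,\nu)$ be the statement that the following are $O(n^{-\nu})$:
\begin{enumerate}
\item[(a)] $\E\|T^\gamma_{I,I'}\|^2$, for each open tensor with $\gamma\geq k$;
\item[(b)] $\E\langle V_JT^\gamma,T^\gamma\rangle$, for each $J$ and each $\gamma\geq k$;
\item[(c)] $\Lambda(R)$, for each $R\in s(-s)_k^2\R[s]$.
\end{enumerate}
Clearly $\mathcal S(1,-2)$ holds.

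\begin{prop}\label{prop:improve}
If $\mathcal S(k,\nu)$ holds, then so does $\mathcal S(k',\nu+\kappa/30)$ for some $k'$.
\end{prop}

\begin{pf}
All relations in this proof hold up to $O(\eps_1n^{-\nu})$. Choose $L$ with $n^2\eps_1^L\leq\eps_1n^{-\nu}$, and take $k'$ large compared with $kL^2$ and $\nu$.

\emph{Step 1: expansion of $Q$.} Let $\gamma,\delta\geq k'$. By \eqref{eq:ell}, $Q(\alpha,\beta,\gamma,\delta)$ is a finite combination of means of products of two traces, each trace being an alternating word in matrices $u_I$ and $u_J^*$. Every index of $C$ or $D$ occurs once in each trace. By \eqref{eq:opnorm} we may drop the products with more than $L$ factors.

In each remaining product, two factors share at least $k$ indices of $C$, and two others share at least $k$ indices of $D$. The mean does not depend on the names of the indices. So we may average all the indices shared by the first pair over the first block, and all those shared by the second pair over the second block. The other indices stay outside the blocks. The mean becomes $\E\langle\mathcal OT,T'\rangle$, where $T,T'$ are tensors as above, with superscripts at least $k$. The operator $\mathcal O$ multiplies the two tensor factors, on the left and on the right, by four words of even length made of the remaining factors.

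If $T$ is open, it has mean square $O(n^{-\nu})$ by (a). If it is closed, it has this property after multiplication by one adjacent factor of $\mathcal O$. This follows from (b), which applies to both tensor factors because $T^\gamma$ is Hermitian. The same holds for $T'$ and $\mathcal O^*$. A non-empty word has two ends, so it can serve both $T$ and $T'$. If any factor of $\mathcal O$ is left unused, \eqref{eq:opnorm} shows that the term is $O(\eps_1n^{-\nu})$.

Only two cases remain. In the first, $\mathcal O$ is the identity. In the second, $T$ and $T'$ are closed and $\mathcal O$ has two factors. These factors then lie in one trace and have the same indices. So they are $u_A,u_A^*$ with $B=\emptyset$, or $u_B,u_B^*$ with $A=\emptyset$. Reading off the coefficients from \eqref{eq:ell}, we get
$$Q(\alpha,\beta,\gamma,\delta)=\E\langle T^\gamma_{A,B},T^\delta_{A,B}\rangle+\epsilon_{\alpha\beta}\,\E\langle V_{AB}T^\gamma,T^\delta\rangle .$$
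Here $\epsilon_{\alpha\beta}=1$ if exactly one of $\alpha,\beta$ vanishes, and $\epsilon_{\alpha\beta}=0$ otherwise.

The two tensors in each pairing use different blocks, but by (C) we may let them use the same one. Indeed, a term with $i$ crossings pairs two open tensors with superscripts $\gamma-i$ and $\delta-i$. It contributes $O(n^{-i-\nu})$ if $i\leq k'-k$, and $O(n^{2-i})$ in any case.

Let $\mathcal I^-=(s)_{k'}\R[s]$. For $R=\sum_{\gamma\geq k'}c_\gamma(s)_\gamma\in\mathcal I^-$, write $T^R=\sum c_\gamma T^\gamma$, and similarly for open tensors. With \eqref{eq:exact} we obtain
\begin{equation}\label{eq:first}
\Lambda\big((-s)_\alpha(-s)_\beta R^2\big)=\E\|T^R_{A,B}\|^2+\epsilon_{\alpha\beta}\,\E\langle V_{AB}T^R,T^R\rangle .
\end{equation}
In particular $\Lambda(-sR^2)\geq0$ and $\Lambda(s^2R^2)\geq0$ for $R\in\mathcal I^-$.

\emph{Step 2: the opposite sign.} Let $\mathcal I^+=(-s)_{k'}\R[s]$, and let $R=\sum_{\alpha\geq k'}c_\alpha(-s)_\alpha\in\mathcal I^+$. Use (C) and \eqref{eq:exact} to compute the mean square moduli of
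$$\sum_\alpha c_\alpha\av_{|A|=\alpha}\ell_{Aa,A}\qquad\text{and}\qquad\sum_\alpha c_\alpha\av_{|A|=\alpha}\ell_{Aa,Ab}.$$
The uncrossed terms give $\Lambda(sR^2)$ and $\Lambda(s^2R^2)$. The terms with $i$ crossings are $Q(\alpha-i,\beta-i,i+1,i)$ and $Q(\alpha-i,\beta-i,i+1,i+1)$. They are handled by (c) if $i\leq k'-k$, and by the weight $n^{-i}$ otherwise. So $\Lambda(sR^2)\geq0$ and $\Lambda(s^2R^2)\geq0$ for $R\in\mathcal I^+$.

\emph{Step 3: conclusion.} By the first two steps, $\Lambda(sR^2)=0$ for $R\in\mathcal I^+\cap\mathcal I^-$. For $R\in\mathcal I^\pm$ and $j\geq1$,
$$\Lambda\big(\pm s(j\pm s)^2R^2\big)=j^2\Lambda(\pm sR^2)+2j\Lambda(s^2R^2)+\Lambda\big(\pm s(sR)^2\big)\geq j^2\Lambda(\pm sR^2).$$
Multiplying $R$ successively by $j\pm s$, for $j=1,\dots,k'-1$, brings it into $\mathcal I^+\cap\mathcal I^-$. Hence $\Lambda(sR^2)=0$ for all $R$ in either ideal. By polarization, $\Lambda$ vanishes on $s(\pm s)_{k'}^2\R[s]$, up to the allowed error. This gives (c) for $k'$. Taking $R=(s)_\gamma$ and $\alpha+\beta\geq1$ in \eqref{eq:first} gives (a) and (b).
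\end{pf}

\subsection{Return to the first derivative}

Fix $\nu$. By Proposition~\ref{prop:improve}, $\mathcal S(k,4\nu+4)$ holds for some $k$. Take $\gamma\geq k+2\nu+2$. Let $K$ be the average of $u_C^*u_C$ over the subsets of size $\gamma$ of a block. We compute $\E\tr K^2$ by (C).

The uncrossed term is $\E\|u_Cu_J^*\|^2$, with $|J|=\gamma$ and $J$ outside the block. It is a contraction of $T^\gamma u_J^*$ with $u_J$, so it is $O(n^{-2\nu-1})$ by (b). A term with $i$ crossings pairs the partial traces of two open tensors with superscript $\gamma-i$. It is handled by (a) if $\gamma-i\geq k$, and by its weight otherwise. So $\E(\tr K)^2\leq n\,\E\tr K^2\lesssim n^{-2\nu}$.

Put $m_j=\E\|u_I\|^2$ for $|I|=j$. We have shown that $m_\gamma\lesssim n^{-\nu}$. Apply (A) to $\tr(u_{Ia}^*u_I)$, and use \eqref{eq:ward} and \eqref{eq:opnorm}. Up to negligible terms,
$$m_{j+1}\geq j\,m_j-O(\eps_1^2)\max_{i\leq j}m_i .$$
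By induction $\max_{i\leq j}m_i\lesssim m_j$, again up to negligible terms. Hence $\tau(f)=m_1\lesssim n^{-\nu}$. As $\nu$ is arbitrary, Theorem~\ref{thm:gap} is proved.

\section{The proof of Theorem~\ref{thm:volume}}\label{sec:volume}

By Proposition~\ref{prop:maps} and Theorem~\ref{thm:gap}, $\tau(f_\iota)$ is negligible for every $\iota$ other than the identity. Theorem~\ref{thm:volume} follows from Propositions~\ref{prop:moderate} and~\ref{prop:large} below, the latter being applied with $A+3$ in place of $A$.

\subsection{Trace fields of moderate degree}

Let $\D=\prod_{\iota\neq{\rm id}}\D_\iota$. Let $\Delta$ be the stabilizer of the $\mathcal O_k$-lattice of Theorem~\ref{thm:hodge} in $\mathbf G(k)\cap\mathbf G(k\otimes\R)^0$. This is a congruence group containing $\Gamma$. Put $S=\Delta\backslash(\B^n\times\D)$. We need two known facts about $S$.

The first is property $(\tau)$, due to Clozel \cite{Cl}, in the quantitative form of \cite[Section 3]{GMO}. For functions on $S$ of mean zero, the matrix coefficients of $PU(n,1)$ decay at least like $e^{-t/4}$ in the displacement $t$. Only the multiplicative constant depends on $\Delta$. A spherical function with eigenvalue $s(2n-s)$, $s<n$, decays like $e^{-st}$. So for such functions
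\begin{equation}\label{eq:tau}
\int_S|d_xF|^2\geq\tfrac12\int_SF^2,
\end{equation}
where $d_x$ is the differential along $\B^n$.

The second is the volume estimate of Prasad and Borel--Prasad. Let $v$ be the volume of a unit ball in $\D$. Then
\begin{equation}\label{eq:prasad}
\log(\vol(S)/v)\geq d\left(\tfrac12n^2\log n-O(n^2)\right).
\end{equation}
We recall why this is uniform. In the simply connected group, the preimage of $\Delta$ normalizes a principal arithmetic subgroup. Give the compact form volume $1$. By \cite{Pr}, the covolume of that subgroup is
$$D_k^{n(n+2)/2}(D_E/D_k^2)^{s}\Big(\prod_{j=1}^n\frac{j!}{(2\pi)^{j+1}}\Big)^d\prod_{\mathfrak p}e_{\mathfrak p},\qquad s\geq\tfrac14(n-1)(n+2),$$
where $D_k$ and $D_E$ are the absolute discriminants. All $e_{\mathfrak p}$ exceed $1$. Moreover $e_{\mathfrak p}\geq2^{n/2-1}$ on the set $T$ of places where the group is not quasi-split, or the parahoric is not special, or it is not hyperspecial although $E/k$ is unramified \cite[Proposition 2.10]{Pr}. By \cite[Sections 2, 5 and 6]{BP}, the index of the principal subgroup in its normalizer is at most $(n+1)^{O(d)+2|T|}D_E^3$. So the covolume of $\Delta$ is at least $e^{-O(dn^2)}(\prod j!)^d$. To get $\vol(S)$, one multiplies by the volume of the compact dual of $\B^n\times\D$. That volume is at least $e^{-O(dn^2)}v$, since the dual has bounded curvature and injectivity radius $\pi/2$.

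\begin{prop}\label{prop:moderate}
Fix $B$. If $n$ is large and $d\leq n^B$, then $\log\vol(X)\geq d(\frac12n^2\log n-Cn^2)$, where $C$ is an absolute constant.
\end{prop}

\begin{pf}
By \eqref{eq:prasad} it suffices to prove $v\vol(X)\geq\frac12\vol(S)$. This is clear if $\D$ is a point. Otherwise let $m\leq dn^2$ be the real dimension of $\D$, and let $\mathbf f=(f_\iota):\B^n\to\D$. On $\Gamma\backslash(\B^n\times\D)$ consider
$$F(x,y)=\max\big(0,1-\dist(y,\mathbf f(x))\big).$$
By volume comparison, the ball of radius $1-1/m$ in $\D$ has volume $\gtrsim v$. Hence
$$\int F^2\gtrsim\frac{v\vol(X)}{m^2},\qquad\int|d_xF|^2\lesssim n\,v\vol(X)\sum_{\iota\neq{\rm id}}\tau(f_\iota).$$
The ratio of the second integral to the first is therefore negligible.

On $S$ put $\widehat F=(\sum_{\gamma\in\Gamma\backslash\Delta}F^2\circ\gamma)^{1/2}$. It has the same $L^2$ norm as $F$, and $\int|d_x\widehat F|^2\leq\int|d_xF|^2$ by Cauchy--Schwarz. By \eqref{eq:tau}, it differs from its mean by $o(\|\widehat F\|_2)$ in $L^2$. So it is non-zero on at least half of $S$. But the set where it is non-zero has volume at most $v\vol(X)$.
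\end{pf}

\subsection{The thin part}

The next statement is a quantitative form of the Kazhdan--Margulis theorem. Its proof follows Furstenberg's proof of the Borel density theorem. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Lie algebra of $PU(n,1)$. For $\omega=\Gamma g\in\Omega$, let $\mathfrak n_R(\omega)$ be the span of the $Z\in\mathfrak g$ with $\|\ad Z\|_\infty\leq e^{-R}$ and $\exp Z\in g^{-1}\Gamma g$.

\begin{prop}\label{prop:thick}
There is an absolute constant $c_0$ such that, for $n$ large and $R=n^{c_0}$, we have $\mathfrak n_R=0$ on at least $9/10$ of $\Omega$.
\end{prop}

\begin{pf}
First, $\mathfrak n_R\neq\mathfrak g$ for $R\geq6$. Indeed, suppose $\mathfrak n_R\neq0$, and take $\gamma\neq1$ in $g^{-1}\Gamma g$ with $\|\Ad\gamma-1\|_\infty$ minimal. Its commutator with any of the elements $\exp Z$ is smaller still, hence trivial. So $\gamma$ centralizes $\mathfrak n_R$.

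The spaces $\mathfrak n_R$ decrease with $R$. So there is an $R\in[10,n^{c_0}]$ such that $\mathfrak n_{R-4}=\mathfrak n_{R+4}$ outside a set of measure $n^{3-c_0}$. Outside this set, $\mathfrak n_R(\omega\exp(-H))=e^{\ad H}\mathfrak n_R(\omega)$ for every unit vector $H\in\mathfrak p$.

Let $\Pi_t$ be the orthogonal projection onto $e^{t\ad H}\mathfrak n_R(\omega)$. The operator $\ad H$ is symmetric, and the derivative of $\tr(\Pi_t\ad H)$ is $\|[\ad H,\Pi_t]\|^2$. This derivative varies by a bounded factor on $[0,1]$. By invariance of the measure, we get $\E\|[\ad H,\Pi_0]\|^2\lesssim n^{5-c_0}$.

If $\mathfrak n_R\neq0$, then $\Pi_0$ is at distance at least $\frac12$ from the scalars. The Casimir operator of $SU(n+1)$ on ${\rm End}(\mathfrak g_\C)$ has the scalars as kernel, and its other eigenvalues are bounded below. Also $\mathfrak g$ is spanned by the standard basis of $\mathfrak p$ and its brackets. So $\sum_H\|[\ad H,\Pi_0]\|^2\geq n^{-O(1)}$, the sum being over that basis. It remains to take $c_0$ large.
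\end{pf}

The condition in the proposition does not depend on the frame. We call the corresponding points \emph{thick}. By packing in $PU(n,1)$, if $y\in\B^n$ is thick, then any unit ball contains $\gamma y$ for at most $\exp(n^{c_0+3})$ elements $\gamma\in\Gamma$.

\subsection{A height gap}

\begin{prop}\label{prop:height}
Let $L$ be a number field and $a,b\in SL_{n+1}(\mathcal O_L)$. Let $\alpha,\alpha_1,\dots,\alpha_n\in L$ be the eigenvalues of $a$, and suppose that no $\beta_j=\alpha_j/\alpha$ is a root of unity. Suppose that for each $\iota:L\to\C$ there is a Hermitian norm in which $a^{\pm1}$ and $b^{\pm1}$ have norm at most $e^{t_\iota}$, with $\av_\iota t_\iota\leq n^{-10}$. Let $\Pi$ be the spectral projection of $a$ for $\alpha$. If $n$ is large, then $\xi=\tr(\Pi b\Pi b^{-1})$ is $0$ or $1$.
\end{prop}

\begin{pf}
Let $\beta=\beta_j$, $N=n^3$ and $K=\binom N2$. The Vandermonde determinant $V$ of $1,\beta,\dots,\beta^{N-1}$ is a non-zero integral multiple of $(1-\beta)^K$. At each embedding, Hadamard's inequality and the product expansion of $V$ give
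$$\frac1K\log|V|\leq\min\Big(\frac{\log N}{N-1},\ \log\big(N|1-\beta|\big)\Big)+O(Nt_\iota).$$
Also $0\leq\av_\iota\log|1-\beta|\leq\av_\iota\frac1K\log|V|$. Let $\mathcal B_j$ be the set of embeddings with $|1-\beta_j|\leq N^{-2}$. It follows that
\begin{equation}\label{eq:vdm}
\av_\iota\log|1-\beta_j|+\av_\iota\Big(1_{\mathcal B_j}\big|\log|1-\beta_j|\big|\Big)\lesssim n^{-3}\log n .
\end{equation}

Suppose $\xi(1-\xi)\neq0$. We sum $\log|\xi(1-\xi)|$ over all places, divided by $[L:\Q]$, using $\Pi=\prod_j(a/\alpha-\beta_j)/(1-\beta_j)$. The finite places contribute at most $4\sum_j\av_\iota\log|1-\beta_j|=o(1)$.

Call $\iota$ bad if $t_\iota>n^{-8}$ or if $\iota$ lies in some $\mathcal B_j$. The proportion of bad embeddings is $O(n^{-2}\log n)$. At every embedding,
$$\log|\xi(1-\xi)|\lesssim n\log n+nt_\iota+\sum_j1_{\mathcal B_j}\big|\log|1-\beta_j|\big| .$$
By \eqref{eq:vdm}, the bad embeddings contribute at most $o(1)$.

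At the other embeddings, $a$ and $b$ are within $O(n^{-8})$ of unitary matrices. The eigenvalues of $a$ can then be matched within $O(n^{-7})$ with those of its unitary part, whereas $|\alpha-\alpha_j|\gtrsim n^{-6}$. Integrating the resolvents around $\alpha$, we see that $\Pi$ is within $o(1)$ of an orthogonal projection of rank one. So $\xi$ is within $o(1)$ of $[0,1]$, and $|\xi(1-\xi)|\leq\frac13$.

The total is at most $-\log3+o(1)$, contrary to the product formula.
\end{pf}

\subsection{Trace fields of large degree}

\begin{prop}\label{prop:large}
For every $A>0$ there is a $B$ such that, if $n$ is large and $d\geq n^B$, then $\log\vol(X)\geq n^A$.
\end{prop}

\begin{pf}
Suppose $\log\vol(X)<n^A$, and put $r=n^{A+c_0+4}$. Consider the $\Gamma$-invariant distance
$$\varrho(x,y)=\av_\iota\dist(f_\iota(x),f_\iota(y)).$$
Its mean over the geodesic segments of $X$ with length in $[r-1,r]$ is at most $r/d+r\max_{\iota\neq{\rm id}}\tau(f_\iota)^{1/2}$. This is at most $n^{-11}$ if $B$ is large. So at least half of these segments have two thick ends and satisfy $\varrho\leq10n^{-11}$. Call them good.

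The space of segments has volume $\vol(X)e^{2nr+o(r)}$. Projecting it to $X\times X$, we find $x,y\in\B^n$ such that $[x,\gamma y]$ is good for at least $e^{2nr-o(r)}$ elements $\gamma$. Since $y$ is thick, at most $e^{2nr-r/10+o(r)}$ of these segments leave $x$ within an angle $e^{-r/10}$ of a given direction. The same holds at $y$ for the segments $[y,\gamma^{-1}x]$. So we can choose three good segments, given by $\gamma_1,\gamma_2,\gamma_3$, whose mutual angles at both ends are at least $e^{-r/10}$.

These segments form a theta graph in $X$, whose universal cover is a tree mapping to $\B^n$. Its edges have length at least $r-1$, and the Gromov products at its vertices are at most $r/10+O(1)$. As $\B^n$ is CAT$(-1)$, a path in the tree loses at most $r/5+O(1)$ of its length at each vertex, and stays within $r/10+O(1)$ of a geodesic.

Put $a=\gamma_1\gamma_2^{-1}$ and $b=(\gamma_1\gamma_3^{-1})^2$. Then $a$ is loxodromic. The axes of $a$ and $bab^{-1}$ are three edges apart in the tree, so they are at least $r$ apart in $\B^n$. Let $\alpha$ be the attracting eigenvalue of a lift of $a$ to $SU(n,1)$, and let $v_\pm$ be its null eigenvectors. Then
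$$\xi=\tr(\Pi b\Pi b^{-1})=\frac{\langle bv_+,v_-\rangle\langle v_+,bv_-\rangle}{\langle v_+,v_-\rangle\langle bv_+,bv_-\rangle}$$
is the cross-ratio of the ends of the two axes. Up to $O(1)$, $\log|\xi|$ is twice the distance between them. So $|\xi|>1$.

We now check that Proposition~\ref{prop:height} applies. By Theorem~\ref{thm:hodge}, the preimage of $\Gamma$ in $SU(n,1)$ is conjugate into $SL_{n+1}(\mathcal O_L)$ for a large enough number field $L\supset k$. Each embedding of $L$ gives, projectively, a Galois conjugate of $\Gamma$ or its dual. In the Hodge norm at $f_\iota(x)$, an element $\gamma$ has norm at most $\exp\dist(f_\iota(x),f_\iota(\gamma x))$. Finally $|\beta_j|<1$ for all $j$, and $\varrho(x,ax)+\varrho(x,bx)\leq60n^{-11}$. Hence $\xi\in\{0,1\}$, a contradiction.
\end{pf}

\subsection{The smallest lattices}

We deduce Theorem~\ref{thm:siegel}. By Theorems~\ref{thm:hodge} and~\ref{thm:volume}, a non-arithmetic lattice has $\log\vol(X)\geq n^2\log n-O(n^2)$. So it is enough to find a cocompact and a non-cocompact lattice, both torsion-free, with $\log\vol(X)=\frac12n^2\log n+O(n^2)$.

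In the non-cocompact case, take the standard Hermitian form over $\Q(\sqrt{-3})$. In the cocompact case, take the division algebra of degree $n+1$ over $\Q(\sqrt{-7})$ that is ramified only above $2$, with invariants $\pm1/(n+1)$. It has an involution of the second kind whose unitary group has signature $(n,1)$ and is quasi-split at all primes other than $2$ and $3$, see \cite[Section 2]{Cl2}.

In both cases, choose a principal arithmetic subgroup that is hyperspecial outside $\{2,3,7\}$, and pass to its principal congruence subgroup of level $5$. The image in $PU(n,1)$ is torsion-free. The index, the discriminant term and the local factors in Prasad's formula are all $e^{O(n^2)}$. So the covolume is $e^{O(n^2)}\prod_{j\leq n}j!$, as required.

\end{document}
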